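\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\Var}{{\mathcal V}}
\newcommand{\bB}{{\mathbb B}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\demph}[1]{{\sl #1}}

\title{Newton polytopes and sparse factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 Let $f$ be an integer polynomial in any number of variables, given by its terms with
 exponents in binary.
 For each fixed $T$, we give a deterministic polynomial-time algorithm that lists the
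 divisors of $f$ with at most $T$ terms, up to cyclotomic factors.
 The list includes every irreducible factor with at most $T$ terms, whatever its degree
 and its cofactor.
 This answers, over $\bQ$, a question of Avenda\~no, Krick, and Sombra.
 The algorithm rests on a lifting theorem: apart from cyclotomic factors, such a
 divisibility is obtained by a monomial substitution from a divisibility between
 polynomials of small degree in fewer than $T$ variables.
\end{abstract}

\maketitle

%
\section*{Introduction}

The equation of a hypersurface may be short even when its degree is enormous.
If the hypersurface is reducible, we would like to know the Newton polytopes and the
equations of its components.
Hauenstein and Sottile~\cite{HS} obtain the Newton polytope of a component by following the
points of a witness set, and then find its equation by interpolation.
A witness set has as many points as the degree, and the cost of classical factoring
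algorithms also grows at least linearly with the degree.
For a \demph{lacunary} polynomial, which is given by its terms with exponents in binary,
these costs are exponential in the size of the input.

A lacunary polynomial may have factors with exponentially many terms, as $x^p-1$ does, so
we can only hope to find its short factors quickly.
Those of small degree are well understood.
Cucker, Koiran, and Smale found the integer roots in polynomial time~\cite{CKS}, and
H.W.~Lenstra found the irreducible factors of bounded degree~\cite{Len99}.
This was extended to several variables in~\cite{KK06,AKS,Gre16}.
Avenda\~no, Krick, and Sombra~\cite{AKS} asked whether the bound on the degree can be
replaced by a bound on the number of terms, and in particular whether trinomial factors
can be found in polynomial time.
Grenet~\cite{Gre16} raised the question again, noting that no algorithm was known in one
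variable and that the problem might be hard.
Roche~\cite[Open Problem 7]{Roche} asks for a single sparse factor, in time that is also
polynomial in its number of terms.
The only factors of high degree for which his survey reports an efficient algorithm are the
roots of perfect powers~\cite{GR11}.
The recent algorithms of~\cite{CS,BKRS} concern factors of bounded degree in each variable.

We answer the question of Avenda\~no, Krick, and Sombra over $\bQ$, in any number of
variables.
Given $T$ and a lacunary polynomial $f$ of size $\sigma$, our algorithm runs in
deterministic time $(T\sigma)^{O(T^2)}$.
It returns a list of divisors of $f$, each with at most $T$ terms, such that every divisor
with at most $T$ terms is a member of the list times a product of cyclotomic polynomials.
Some such allowance is necessary, as $x^N-1$ can have superpolynomially many binomial
divisors.
This also solves Roche's problem for each fixed number of terms.
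We do not obtain a running time that is polynomial in $T$.

The difficulty is that the exponents of the factor are unknown, and that it may have about
the same degree as $f$, so that $f$ need not have gaps to exploit.
We regard the monomials of the factor as new variables, subject only to the short
multiplicative relations among them, and prove that the divisibility persists in these
variables.
A comparison of Newton polytopes then shows that the unknown exponents solve one of
polynomially many linear systems.

Lifting a lacunary polynomial to several variables is an idea of Schinzel~\cite{Sch}.
It is used in~\cite{FGS,AS} with the number of terms of $f$ held fixed.
Here $f$ is arbitrary, and we need bounds that are polynomial in its size.
We get them by combining Lenstra's gap theorem with a dimension count, modeled on the
F{\o}lner set argument, due to Tamari, that produces common multiples in the group ring of
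an amenable group.
The count yields an auxiliary multiplier.
Giorgi, Grenet, and Perret du Cray~\cite{GGP} used explicit multipliers to test
divisibility by polynomials of a special shape.
Roots of unity are treated with a theorem of Mann~\cite{Mann} and a device of Beukers and
Smyth~\cite{BS}.

Section~\ref{S:poly} fixes our notation for Newton polytopes and defines models and lifts.
Section~\ref{S:gaps} collects the facts we need about gaps and roots of unity.
In Section~\ref{S:lift} we prove the lifting theorem (Theorem~\ref{T:lift}) and deduce a
divisibility test (Theorem~\ref{T:divide}).
Section~\ref{S:find} contains the algorithm for sparse factors (Theorem~\ref{T:main} and
Remark~\ref{R:algorithm}), and a second algorithm for factors that have small degree in a
few unknown monomials (Theorem~\ref{T:monomials}).
Section~\ref{S:tri} treats trinomials.

%
\section{Polynomials and their lifts}\label{S:poly}

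\subsection{Laurent polynomials and Newton polytopes}
A \demph{lattice} $M$ is a free abelian group of finite rank, and $M_\bR:=M\otimes\bR$.
The ring $\bQ[M]$ of Laurent polynomials has basis the monomials $y^m$ for $m\in M$.
It has unique factorization, and its units are the polynomials with one term.
Divisors are always considered up to units.
When $M=\bZ^n$ we write $x^b$ for the monomials.

For nonzero $G\in\bQ[M]$, write $\sA(G)$ for its support and $\sN(G)$ for its Newton
polytope, the convex hull of $\sA(G)$.
For a linear function $\lambda$ on $M_\bR$, let $G_\lambda$ be the sum of the terms of $G$
at whose exponents $\lambda$ is largest.
Then
\begin{equation}\label{Eq:Ostrowski}
   \sN(GH)\ =\ \sN(G)+\sN(H)\qquad\mbox{and}\qquad (GH)_\lambda\ =\ G_\lambda H_\lambda\,.
\end{equation}
Thus a translate of $\sN(G)$ lies in $\sN(GH)$, and each edge of $\sN(G)$ has a translate
lying in an edge of $\sN(GH)$.

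By the Vandermonde determinant, a nonzero root of a univariate polynomial with $t$ terms has
multiplicity less than $t$.
Restricting to a general monomial curve gives the same bound for the multiplicity of an
irreducible factor in several variables.

Let $\Phi_k$ be the minimal polynomial of a primitive $k$th root of unity.
A \demph{cyclotomic polynomial} in $\bQ[M]$ is $\Phi_k(y^u)$ with $u\in M$ primitive.
It is irreducible and its Newton polytope is a segment.
For any $u\neq0$, the polynomial $\Phi_k(y^u)$ is a product of cyclotomic polynomials.

Throughout, the input is a Laurent polynomial
\[
   f\ =\ \sum_{b\in\sA(f)}c_b\,x^b\,,\qquad c_b\in\bZ\smallsetminus\{0\}\,,
\]
in $n$ variables with $t\geq2$ terms.
Its \demph{size} $\sigma$ is the least integer such that $n,t\leq\sigma$ and all coefficients
and all entries of exponents have absolute value at most $2^\sigma$.
This is polynomially related to the bit length of $f$.
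Running times count bit operations, and all implied constants are absolute.
We use that a polynomial over $\bQ$ of degree $d_i$ in the $i$th variable can be factored
deterministically in time polynomial in $\prod_i(d_i+1)$ and the bit length of its
coefficients~\cite{Len84}.

\subsection{Lifts}
A homomorphism $\varphi\colon M\to\bZ^n$ induces the monomial substitution
$y^m\mapsto x^{\varphi(m)}$, which we also call $\varphi$.
Suppose that $M_\bR$ has a norm, and set $\bB(R):=\{m\in M : \|m\|\leq R\}$.

Let $D>0$ be such that $\varphi$ is injective on $\bB(2tD)$.
Join $b,b'\in\sA(f)$ by an edge when $b-b'\in\varphi(\bB(2D))$, and call the connected
components of this graph \demph{classes}.
Choose a point $b_\gamma$ in each class $\gamma$.
For $b\in\gamma$ there is a unique $m_b\in\bB(2(t{-}1)D)$ with $\varphi(m_b)=b-b_\gamma$.
The \demph{$D$-lifts} of $f$ are the polynomials
\begin{equation}\label{Eq:lifts}
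   F_\gamma\ :=\ \sum_{b\in\gamma}c_b\,y^{m_b}\,,
   \qquad\mbox{so that}\qquad
   f\ =\ \sum_\gamma x^{b_\gamma}\varphi(F_\gamma)\,.
\end{equation}
Each lift is nonzero and has $0$ in its support.
If $G$ divides every lift, then $\varphi(G)$ divides $f$.
Theorem~\ref{T:lift} is a converse.

\subsection{Models}
Let $a=(a_1,\dotsc,a_r)$ be a list of vectors in $\bZ^n$, and define
$\varphi_a\colon\bZ^r\to\bZ^n$ by $\varphi_a(k)=\sum_j k_ja_j$.
A \demph{model} for $a$ is a lattice $M=\bZ^r/\Lambda$ with
$\Lambda\subset\ker\varphi_a$, together with the induced map $\varphi\colon M\to\bZ^n$.
The norm of the image of $k$ is its Euclidean distance from $\Lambda_\bR$.
We write $|k|$ for Euclidean length.

\begin{lemma}\label{L:model}
 For every positive integer $R$ there is a model for $a$ such that
 \begin{enumerate}
  \item $\varphi$ is injective on $\bB(R)$,
  \item every $m\in M$ has a representative $k\in\bZ^r$ with $|k|\leq\|m\|+rR$, and
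  \item $\Lambda_\bR$ is spanned by vectors of $\Lambda$ of length at most $(r+2)R$.
 \end{enumerate}
 It is found by at most $r+1$ searches through the vectors in $\bZ^r$ of length at most
 $(r+2)R$.
\end{lemma}

\begin{proof}
 We choose $k_1,k_2,\dotsc\in\ker\varphi_a$ in turn, each at a positive distance of at most
 $2R$ from the span of its predecessors.
 After $j$ choices, let $\Lambda$ be the set of integer points in the span of
 $k_1,\dotsc,k_j$.
 It lies in $\ker\varphi_a$, and $\bZ^r/\Lambda$ is a lattice.
 Subtracting from any $k\in\bZ^r$ suitable integer multiples of $k_j,\dotsc,k_1$, in this
 order, makes its component along each of the $j$ Gram--Schmidt directions at most $R$ in
 length.
 So (2) holds at every stage.
 If (1) fails, then $\ker\varphi$ contains a nonzero vector of norm at most $2R$.
 By (2) it has a representative of length at most $(r+2)R$, which we take as $k_{j+1}$.
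 This happens at most $r$ times.
\end{proof}

%
\section{Gaps and roots of unity}\label{S:gaps}

We quote two results.
The first is Lenstra's gap theorem, with a weaker constant.

\begin{lemma}[{\cite[Proposition 2.3]{Len99}}]\label{L:gap}
 Let $h=h_1+h_2\in\bZ[z,z^{-1}]$ have at most $t$ terms and coefficients of absolute value
 at most $H$.
 Suppose that every exponent of $h_2$ exceeds every exponent of $h_1$ by more than
 $2d(\log 3d)^3\log(tH)$.
 Then every nonzero root of $h$ that has degree at most $d$ over $\bQ$ and is not a root of
 unity is a root of both $h_1$ and $h_2$.
\end{lemma}

The second is Mann's theorem~\cite{Mann}.
Let $N_T\leq4^T$ be the product of the primes up to $T$.
Suppose that $\sum_i q_i\zeta_i=0$ is a sum of at most $T$ roots of unity with nonzero
rational coefficients, and that no proper nonempty subsum vanishes.
Then $(\zeta_i/\zeta_j)^{N_T}=1$ for all $i,j$.
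Below, $\theta:=z\frac{d}{dz}$.
A number $\zeta\neq0$ is a root of $h$ of multiplicity at least $\mu$ exactly when
$\theta^jh(\zeta)=0$ for all $j<\mu$.

\begin{lemma}\label{L:cyclo}
 Let $g\in\bQ[\bZ^n]$ be nonzero with at most $T$ terms.
 \begin{enumerate}
  \item If $P$ is cyclotomic, $\mu\geq1$, and $P^\mu$ divides $g$, then there is a multiple
   $Q=\Phi_k(x^v)$ of $P$ such that $Q^\mu$ divides $g$.
   Here $k$ divides $N_T$, and $\bZ v$ is generated by a nonempty set of parallel nonzero
   differences of exponents of $g$.
  \item If $n=1$, $g$ is a product of cyclotomic polynomials, and $p>T$ is prime, then
   $g(x)$ divides $g(x^p)$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 Let $P=\Phi_l(x^u)$ and let $\zeta$ have order $l$.
 Write $g=\sum_b x^bg_b(x^u)$, where $b$ runs over representatives of $\bZ^n/\bZ u$.
 Then $\theta^jg_b(\zeta)=0$ for all $b$ and all $j<\mu$.
 Split each of these sums into minimal vanishing subsums, and let $s\geq 1$ be the greatest
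 common divisor of all differences between exponents that occur in a common subsum.
 By Mann's theorem, the order $k$ of $\zeta^s$ divides $N_T$.
 Every subsum also vanishes at each $\xi$ with $\xi^s=\zeta^s$.
 Taking Galois conjugates, $\Phi_k(z^s)^\mu$ divides every $g_b(z)$.
 This proves (1), with $v=su$.

 For (2), note that $(\zeta^p)^s$ also has order $k$, as $p$ does not divide $N_T$.
 So the multiplicity of $\zeta^p$ as a root of $g$ is at least that of $\zeta$.
\end{proof}

The next lemma is standard, and has a short proof using Newton polytopes.

\begin{lemma}\label{L:square}
 Let $P\in\bQ[M]$ be irreducible and let $\xi$ be a point of finite order in the torus
 ${\rm Hom}(M,\bC^\times)$.
 If $P(y)$ divides $P(\xi y^2)$ in $\bC[M]$, then $P$ is cyclotomic.
\end{lemma}

\begin{proof}
 The finite map $y\mapsto\xi y^2$ sends each component of the hypersurface $\Var(P)$ onto a
 component.
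 So some component $\Var(Q)$, with $Q\in\bC[M]$ irreducible, is mapped to itself by iterates
 $y\mapsto\xi^{N-1}y^N$ with $N$ arbitrarily large.
 Then $Q(y)$ divides $Q(\xi^{N-1}y^N)$, and so does $Q(\zeta y)$ for every point $\zeta$ with
 $\zeta^N=1$.
 By~\eqref{Eq:Ostrowski}, at most $N$ of these are distinct up to units.

 Let the differences of exponents of $Q$ generate a lattice of rank $s$ and of index $I$ in
 its saturation.
 Two polynomials $Q(\zeta y)$ agree up to a unit only if the points $\zeta$ agree on this
 lattice, so at least $N^s/I$ are distinct.
 Hence $s=1$ and we may take $Q=y^u-\alpha$ with $u$ primitive.
 Invariance gives $(\xi^u\alpha)^{N-1}=1$, so $\alpha$ is a root of unity.
 Thus $P$ has a factor in common with some $\Phi_k(y^u)$, and both are irreducible over $\bQ$.
\end{proof}

%
\section{Divisibility via lifting}\label{S:lift}

We show that a divisibility survives lifting once the short relations among the exponents
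have been imposed.
The bound $L$ below depends on neither the rank of $M$ nor the number of terms of $G$.

\begin{theorem}\label{T:lift}
 There is an absolute constant $\kappa\in\bZ$ such that the following holds with
 $L:=\sigma^\kappa$.
 Let $M$ be a normed lattice and $\delta>0$, and let $\varphi\colon M\to\bZ^n$ be a
 homomorphism that is injective on $\bB(2t\delta L)$.
 Suppose that $G\in\bQ[M]$ has no cyclotomic factor and that its support has diameter at
 most $\delta$.
 If $\varphi(G)$ divides $f$, then $G$ divides every $\delta L$-lift $F_\gamma$ of $f$.
\end{theorem}

\begin{theorem}\label{T:divide}
 Let $g\in\bQ[\bZ^n]$ have at most $T$ terms.
 Whether $g$ divides $f$ can be decided deterministically in time $(T\sigma)^{O(T^2)}$ times
 a polynomial in the bit length of $g$.
 If $g$ divides $f$ and has no cyclotomic factor, then $f/g$ has at most $(T\sigma)^{O(T)}$
 terms.
\end{theorem}

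\begin{remark}\label{R:model}
 We will always apply Theorem~\ref{T:lift} in the following way.
 Given positive integers $r$ and $e$, set
 \[
    \delta\ :=\ 2e\,,\qquad R\ :=\ 2t\delta L\,,\qquad\mbox{and}\qquad
    \varrho\ :=\ (r+2)R\ =\ (er\sigma)^{O(1)}\,.
 \]
 Call $k\in\bZ^r$ \demph{short} if $|k|\leq\varrho$.
 There are $\varrho^{O(r)}$ short vectors.
 \demph{The model} of a list $a=(a_1,\dotsc,a_r)$ is the one given by Lemma~\ref{L:model} for
 this $R$, and \demph{the lifts} are the $\delta L$-lifts.
 A polynomial of degree at most $e$ in $r$ variables has an image in $\bQ[M]$ whose support
 has diameter at most $\delta$.
 The lifts are supported in $\bB(R)$, every point of $\bB(R)$ has a short representative, and
 short vectors of $\Lambda$ span $\Lambda_\bR$.

 The dual lattice of $M$ consists of the vectors in $\bZ^r$ orthogonal to $\Lambda$.
 By Cramer's rule and lattice reduction~\cite{LLL}, we can compute a basis for it with entries
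 at most $\varrho^{O(r)}$.
 In the resulting coordinates on $M$, the set $\bB(R)$ lies in a cube of side $\varrho^{O(r)}$,
 which has $\varrho^{O(r^2)}$ lattice points.
 So polynomials supported in $\bB(R)$ can be divided and factored in time $\varrho^{O(r^2)}$
 times a polynomial in the bit length of their coefficients.
 \hfill\qed
\end{remark}

\begin{proof}[Proof of Theorem~$\ref{T:lift}$]
 Rescale the norm so that $\delta=1$.
 Let $P$ be an irreducible factor of $G$ of multiplicity $\mu$.
 We must show that $P^\mu$ divides each $F_\gamma$.
 As $\varphi$ is injective on sets of diameter at most $1$, the polynomial $\varphi(P)$ has as
 many terms as $P$.
 Its $\mu$th power divides $f$, so $\mu<t$, and differences of its exponents have entries of
 absolute value at most $2^{\sigma+1}$.

 We first pass to one variable.
 Set $K:=2^{\sigma+4}L$, $w:=(1,K,\dotsc,K^{n-1})$, and $\Delta:=K^n$.
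 Let $X$ be the set of points of $\bZ^n$ with entries of absolute value at most
 $2^{\sigma+2}L$.
 Then $|X|\leq\Delta$, and on $X$ the map $b\mapsto w\cdot b$ is injective and bounded by
 $\Delta$.
 Define $\omega\colon M\to\bZ$ by $\omega(m):=w\cdot\varphi(m)$, and also write $\omega$ for
 the substitution $y^m\mapsto z^{\omega(m)}$.
 Multiply $P$ by a monomial so that, on $A:=\sA(P)$, the function $\omega$ has its minimum at
 $0$.
 Let it have its maximum $d>0$ at $v\in A$.
 As $\omega$ is injective on $A$, the polynomial $\omega(P)$ has degree $d\leq\Delta$ and a
 nonzero constant term.
 Let $\Sigma$ be the set of sums of at most $L$ elements of $A\cup-A$.
 Then
 \begin{equation}\label{Eq:Sigma}
   \Sigma\subset\bB(L)\,,\qquad \varphi(\Sigma)\subset X\,,\qquad\mbox{and}\qquad
   \sA(f)+\varphi(\Sigma)\subset X\,.
 \end{equation}

 For $j\geq0$ set $h_j:=\sum_b c_b(w\cdot b)^jz^{w\cdot b}=\theta^jh_0$.
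 The polynomial $h_0$ has $t$ terms and is divisible by $\omega(P)^\mu$.
 So $\omega(P)$ divides $h_j$ for $j<\mu$, and its roots have multiplicity less than $t$.
 \smallskip

 \noindent{\it Step 1: Splitting at gaps.}
 Set $C_0:=\lceil 2(\log3\Delta)^3\log(t2^\sigma\Delta^{2t})\rceil$ and
 $C:=\max\{tC_0,5t+1\}$.
 Order $\sA(f)$ by $w\cdot b$, and cut it into \demph{blocks} wherever consecutive values
 differ by more than $C_0d$.
 On each block, $w\cdot b$ varies by at most $Cd$.
 Let $h_{j,\beta}$ be the part of $h_j$ coming from the block $\beta$.

 Suppose that $\alpha$ is a root of $\omega(P)$ of multiplicity $\nu$ and is not a root of
 unity.
 For $j<\mu$ and $i<\nu$ it is a root of $\theta^ih_j$, whose coefficients are at most
 $2^\sigma\Delta^{2t}$ in absolute value.
 By Lemma~\ref{L:gap} it is a root of every $\theta^ih_{j,\beta}$.
 So $h_{j,\beta}$ vanishes at $\alpha$ to order at least $\nu$.
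 \smallskip

 \noindent{\it Step 2: Roots of unity.}
 Let $q$ be the greatest common divisor of $\omega(A)$ and write $\omega(P)=p(z^q)$.
 The character $\chi(m):=\exp(\pi\sqrt{-1}\,\omega(m)/q)$ is a point of finite order in the
 torus, and its set of values on $A$ is $\{1,-1\}$.
 Define
 \[
    Z\ :=\ \bigl(P(\chi y)\,P(y^2)\,P(\chi y^2)\bigr)^t\ \in\ \bQ[M]\,.
 \]
 Its support lies in $5tA$, where $iA$ denotes the set of sums of $i$ elements of $A$.
 The first factor has the same support as $P$ and is not a scalar multiple of it, so it is
 not divisible by $P$.
 Neither are the other two, by Lemma~\ref{L:square}.
 Hence $P$ does not divide $Z$.

 On the other hand, $\omega(Z)=\bigl(p(-z^q)\,p(z^{2q})\,p(-z^{2q})\bigr)^t$.
 As in~\cite{BS}, a root of unity $\eta$ is conjugate to $\eta^2$, $-\eta^2$, or $-\eta$,
 according as its order is odd, twice an odd number, or divisible by $4$.
 So $\omega(Z)$ vanishes to order at least $t$ at every root of unity that is a root of
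 $\omega(P)$.
 With Step 1, this shows that
 \begin{equation}\label{Eq:block}
    \omega(P)\ \mbox{ divides }\ \omega(Z)\,h_{j,\beta}
    \qquad\mbox{for every block $\beta$ and every $j<\mu$.}
 \end{equation}

 \noindent{\it Step 3: A common multiplier.}
 Fix a block $\beta$ with first element $b_0$.
 For $b\in\beta$ set $o_b:=w\cdot(b-b_0)$, so that $0\leq o_b\leq Cd$.
 We claim that there is a polynomial $B\in\bQ[M]$ not divisible by $P$, and polynomials
 $H_b$ supported in $\Sigma$, such that for all $b\in\beta$,
 \begin{equation}\label{Eq:multiplier}
    H_b\ \equiv\ ZB \bmod P
    \qquad\mbox{and}\qquad 0\ \leq\ o_b+\omega(m)\ <\ d\quad\mbox{for }m\in\sA(H_b)\,.
 \end{equation}

 Let $E_\ell$ be the image of $5t\ell A$ in the group $M/\bZ v$.
 These sets increase with $\ell$, as $0\in A$.
 Set $\ell_0:=2Ct(\lceil\log_2\Delta\rceil+1)$.
 Since $\log\Delta=O(\kappa\sigma^2)$, we have $C=O(\kappa^4\sigma^{10})$ and
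 $10t\ell_0+C=O(\kappa^5\sigma^{14})$.
 As $\sigma\geq2$, we may fix $\kappa$ once and for all so that
 \begin{equation}\label{Eq:kappa}
    10t\ell_0+C\ \leq\ \sigma^\kappa\ =\ L\,.
 \end{equation}
 Then $\varphi$ maps $5t\ell_0A$ injectively into $X$, so
 $|E_{\ell_0}|\leq\Delta<(1+\frac{1}{2Ct})^{\ell_0}$.
 Hence there is an $\ell<\ell_0$ with
 \begin{equation}\label{Eq:Folner}
    \varepsilon\ :=\ 2C\bigl(|E_{\ell+1}|-|E_\ell|\bigr)\ <\ |E_\ell|/t\,.
 \end{equation}

 Write $\overline{m}$ for the image of $m$ in $M/\bZ v$, and for $s\in\bZ$ define
 \begin{eqnarray*}
   W_s&:=&{\rm span}\{y^m : \overline{m}\in E_\ell\,,\ s\leq\omega(m)<s+d\}\,,\\
   V&:=&{\rm span}\{y^m : \overline{m}\in E_{\ell+1}\,,\ -Cd\leq\omega(m)<Cd\}\,.
 \end{eqnarray*}
 As $\omega(v)=d$, each coset of $\bZ v$ has exactly one point with $s\leq\omega(m)<s+d$.
 So $\dim W_s=|E_\ell|$ for every $s$, and $\dim V=2C|E_{\ell+1}|$.
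 The space $V$ contains the $(2C-1)|E_\ell|$ linearly independent polynomials $y^mP$ with
 $\overline{m}\in E_\ell$ and $-Cd\leq\omega(m)<(C-1)d$.
 Its image $\overline{V}$ in the domain $\bQ[M]/(P)$ therefore has dimension at most
 $|E_\ell|+\varepsilon$.

 The space $V$ also contains $ZW_0$, since $C\geq5t+1$, and each $W_{-o_b}$.
 On the support of a nonzero multiple of $P$ the function $\omega$ varies by at least $d$, so
 no $W_s$ contains such a multiple.
 As $P$ does not divide $Z$, neither does $ZW_0$.
 These spaces thus give at most $t+1$ subspaces of $\overline{V}$, each of dimension
 $|E_\ell|$ and codimension at most $\varepsilon$.
 Their intersection has dimension at least $|E_\ell|-t\varepsilon$, which is positive
 by~\eqref{Eq:Folner}.
 A nonzero element of it gives $B\in W_0$ and $H_b\in W_{-o_b}$
 satisfying~\eqref{Eq:multiplier}.

 An exponent of $H_b$ has the form $m=m'+iv$ with $m'\in5t\ell A$.
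 Here $0\leq\omega(m')\leq5t\ell d$ and $-Cd\leq\omega(m)<d$, so $|i|\leq5t\ell+C$.
 By~\eqref{Eq:kappa}, $m\in\Sigma$, which proves the claim.
 \smallskip

 \noindent{\it Step 4: Lifting.}
 Let $j<\mu$.
 By~\eqref{Eq:multiplier}, the sum
 \[
    \sum_{b\in\beta}c_b(w\cdot b)^j\,z^{o_b}\,\omega(H_b)
 \]
 is a polynomial in $z$ of degree less than $d$, and it is congruent to
 $z^{-w\cdot b_0}\,\omega(B)\,\omega(Z)\,h_{j,\beta}$ modulo $\omega(P)$.
 By~\eqref{Eq:block} it is divisible by $\omega(P)$, and so it is zero.
 As $w$ is injective on $X$, \eqref{Eq:Sigma} gives
 \[
    \sum_{b\in\beta}c_b(w\cdot b)^j\,x^b\,\varphi(H_b)\ =\ 0\,.
 \]
 If the summands for $b$ and $b'$ have a monomial in common, then
 $b-b'\in\varphi(\bB(2L))$, so $b$ and $b'$ lie in the same class.
 The sum over $\beta\cap\gamma$ therefore vanishes for each class $\gamma$.
 Each $y^{m_b}H_b$ is supported in $\bB(2tL)$, where $\varphi$ is injective, so
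 \[
    0\ =\ \sum_{b\in\beta\cap\gamma}c_b(w\cdot b)^j\,y^{m_b}H_b
     \ \equiv\ ZB\sum_{b\in\beta\cap\gamma}c_b(w\cdot b)^j\,y^{m_b}\ \bmod P\,.
 \]
 As $P$ is prime and does not divide $ZB$, it divides the last sum.

 Let $\Theta$ be the derivation $y^m\mapsto\omega(m)y^m$.
 Since $w\cdot b=\omega(m_b)+w\cdot b_\gamma$, summing over all blocks shows that $P$ divides
 $(\Theta+w\cdot b_\gamma)^jF_\gamma$ for all $j<\mu$.
 Hence it divides $\Theta^jF_\gamma$ for all $j<\mu$.
 Write $F_\gamma=P^iQ$ with $Q$ not divisible by $P$.
 Then $\Theta^iF_\gamma\equiv i!\,(\Theta P)^iQ$ modulo $P$.
 The polynomial $\Theta P$ is nonzero and $\omega$ varies by less than $d$ on its support, so
 $P$ does not divide it.
 Thus $i\geq\mu$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:divide}$]
 We may assume that $\sA(g)=\{0,a_1,\dotsc,a_r\}$ with $1\leq r<T$.
 Take the model of $a$ with $e=1$.
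 Then $g=\varphi(G)$, where $G$ is the image of a polynomial of degree one.
 Factor $G$, and let $G_*$ be the product, with multiplicities, of its irreducible factors
 that are not cyclotomic.
 We claim that $g$ divides $f$ if and only if
 \begin{enumerate}
  \item $G_*$ divides every lift $F_\gamma$, and
  \item every $\Phi_k(x^v)^\mu$ that divides $g$, with $\mu<T$ and $k,v$ as in
   Lemma~\ref{L:cyclo}(1), also divides $f$.
 \end{enumerate}
 Both conditions are necessary, the first by Theorem~\ref{T:lift}.
 Conversely, (1) implies that $\varphi(G_*)$ divides $f$.
 This accounts for all irreducible factors of $g$ that are not cyclotomic, with their
 multiplicities, because $\varphi(G/G_*)$ is a product of cyclotomic polynomials.
 By Lemma~\ref{L:cyclo}, (2) accounts for the cyclotomic factors.

 Condition (1) is checked as in Remark~\ref{R:model}.
 In (2) there are $2^{O(T^2)}$ triples $(k,v,\mu)$.
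 To test whether $\Phi_k(x^v)^\mu$ divides a polynomial $h$, write $h=\sum_bx^bh_b(x^v)$ with
 $b$ running over representatives of $\bZ^n/\bZ v$.
 Then test whether $\Phi_k$ divides each $\theta^jh_b$ for $j<\mu$, after reducing its
 exponents modulo $k\leq4^T$.

 If $g$ divides $f$ and has no cyclotomic factor, then $G=G_*$ and
 $f/g=\sum_\gamma x^{b_\gamma}\varphi(F_\gamma/G)$.
 As $0\in\sA(G)$, each quotient $F_\gamma/G$ is supported in $\bB(R)$, which has
 $(T\sigma)^{O(T)}$ points.
\end{proof}

\begin{example}
 Neither the injectivity of $\varphi$ nor the absence of cyclotomic factors may be dropped
 from Theorem~\ref{T:lift}.
 The trinomial $2+2x^N+x^{2N}$ divides $4+x^{4N}$.
 It is the image of $2+2y_1+y_2$, whose Newton polytope is a triangle and which therefore
 divides no binomial.
 After we impose the short relation $y_2=y_1^2$, the divisibility does lift, as
 $2+2y+y^2$ divides $4+y^4$.
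 Next, $x-1$ divides $x^N-1$, but for $M=\bZ$ and large $N$ the two lifts are constants.

 Step 2 of the proof is needed because $\varphi(G)$ may have cyclotomic factors when $G$ has
 none.
 For instance, $1+x+x^2$ divides $1+x^a+x^b$ whenever $a\equiv1$ and $b\equiv2$ modulo $3$.
 \hfill\qed
\end{example}

%
\section{Newton polytopes via short relations}\label{S:find}

In Section~\ref{S:lift} the divisor was known.
We now find it.
If $G$ divides a lift $F_\gamma$, then a translate of $\sN(G)$ lies in $\sN(F_\gamma)$.
So the values of $\varphi$ on $\sA(F_\gamma)$, which are differences of exponents of $f$,
determine its values on differences of exponents of $G$.

\begin{theorem}\label{T:main}
 There is a deterministic algorithm that, given $f$ and $T\geq2$, computes in time
 $(T\sigma)^{O(T^2)}$ a list of divisors of $f$, each having between $2$ and $T$ terms, with
 the following property.
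 Every divisor of $f$ having between $2$ and $T$ terms is a member of the list times a
 possibly empty product of cyclotomic polynomials.

 In particular, the list contains every irreducible factor of $f$ with at most $T$ terms, and
 every nonunit divisor with at most $T$ terms and no cyclotomic factor.
 It contains a proper divisor of $f$ whenever $f$ has a proper nonunit divisor with at most
 $T$ terms.
\end{theorem}

\begin{theorem}\label{T:monomials}
 There is a deterministic algorithm that, given $f$ and positive integers $r$ and $e$,
 computes in time $(er\sigma)^{O(r^2)}$ a list of divisors of $f$ containing every irreducible
 factor that is not cyclotomic and has the form $G_0(x^{a_1},\dotsc,x^{a_r})$, for some
 $a_1,\dotsc,a_r\in\bZ^n$ and some polynomial $G_0$ over $\bQ$ of degree at most $e$.
\end{theorem}

The vectors $a_j$ are not part of the input.
When they are the standard basis of $\bZ^n$, these are the factors of bounded degree found
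in~\cite{Len99,KK06,AKS,Gre16}.

\begin{remark}\label{R:algorithm}
 Here is the algorithm of Theorem~\ref{T:main}.
 We use Remark~\ref{R:model} with $e=1$.
 Let $\sD\subset\bZ^n$ consist of all differences of exponents of $f$, including $0$, together
 with all vectors $su$ in which $u$ is primitive and parallel to a nonzero difference, and
 $1\leq s\leq2^{\sigma+1}$ has no prime factor greater than $T$.
 Then $|\sD|=\sigma^{O(T)}$.
 For each $r=1,\dotsc,T{-}1$, do the following.
 \begin{enumerate}
  \item For all linearly independent short vectors $k_1,\dotsc,k_r\in\bZ^r$ and all
   $d_1,\dotsc,d_r\in\sD$, solve
   \begin{equation}\label{Eq:system}
      k_{i1}a_1+\dotsb+k_{ir}a_r\ =\ d_i\qquad i=1,\dotsc,r\,.
   \end{equation}
   Keep the solution if $0,a_1,\dotsc,a_r$ are distinct integer vectors.
  \item For each solution, compute its model.
   Let $A\subset M$ consist of $0$ and the images of the standard basis of $\bZ^r$.
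   Let $\sP$ consist of the irreducible factors of the lifts, and of the cyclotomic
   polynomials whose Newton polytope has a translate in a segment joining two points of $A$.
  \item For each set of at most $r$ powers $P^\mu$ with $P\in\sP$ and $1\leq\mu<T$, compute the
   space of polynomials supported in $A$ that are divisible by all of them.
   If it is one-dimensional and spanned by $G$, use Theorem~\ref{T:divide} to test whether
   $\varphi(G)$ divides $f$, and if so add $\varphi(G)$ to the list.
 \end{enumerate}
 There are $(T\sigma)^{O(T^2)}$ systems~\eqref{Eq:system}.
 The lifts and the set $A$ lie in a cube of side $\varrho^{O(r)}$, and
 $\deg\Phi_k\geq\sqrt{k/2}$, so $|\sP|\leq\varrho^{O(r)}$.
 Thus Step (3) examines $(T\sigma)^{O(T^2)}$ sets for each solution.
 Each gives a linear system of size $(T\sigma)^{O(T^2)}$, whose unknowns are the coefficients
 of $G$ and of the quotients $G/P^\mu$.
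 This gives the stated running time.
 \hfill\qed
\end{remark}

\begin{proof}[Proof of Theorem~$\ref{T:main}$]
 Every member of the list divides $f$ and has between $2$ and $T$ terms.
 Call such a divisor \demph{reduced} if it is not the product of another such divisor with a
 nonempty product of cyclotomic polynomials.
 It suffices to show that every reduced divisor $g$ is listed.
 Write $\sA(g)=\{0,a_1,\dotsc,a_r\}$, and define $M$, $G$, and $G_*$ as in the proof of
 Theorem~\ref{T:divide}.
 The support of $G$ is the set $A$ of Remark~\ref{R:algorithm}, so $\sN(G)$ has full dimension
 in $M_\bR$.
 By Theorem~\ref{T:lift}, $G_*$ divides every lift.

 If $G_*$ is not a unit, let $U\subset M_\bR$ be the linear space parallel to the affine hull
 of $\sN(G_*)$.
 Otherwise, let $U$ be the line parallel to the Newton polytope of some cyclotomic factor of
 $G$.
 We claim that $U=M_\bR$.
 Write $G=G'G''$, where $G'$ is the product of the irreducible factors whose Newton polytopes
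 lie in translates of $U$.
 Then $G'$ is not a unit, and $G''$ is a product of cyclotomic polynomials, which is nonempty
 if $U\neq M_\bR$.
 For a general linear function $\lambda$ vanishing on $U$, the restriction $G''_\lambda$ is a
 single term and $G'_\lambda=G'$.
 By~\eqref{Eq:Ostrowski}, $G'$ has as many terms as $G_\lambda$, and hence at most $T$.
 Since $g=\varphi(G')\varphi(G'')$ is reduced, the claim follows.

 We next show that Step (1) finds $a$.
 Suppose first that $G_*$ is not a unit.
 Then $\sN(G_*)$ has full dimension, and so does $\sN(F_\gamma)$ for any lift.
 Some of the exponents $m_b$ of $F_\gamma$ therefore form a basis of $M_\bR$.
 They have short representatives, and $\varphi(m_b)=b-b_\gamma\in\sD$.
 Together with a basis of $\Lambda_\bR$ consisting of short vectors of $\Lambda$, on which
 $\varphi_a$ vanishes, these give a system~\eqref{Eq:system} with solution $a$.

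 Suppose instead that $G_*$ is a unit.
 Then $M$ has rank one.
 A generator $m$ has norm at most $1$, and so it has a short representative.
 Write $\varphi(m)=su$ with $u$ primitive and $s\geq1$.
 Then $g=\Psi(x^{su})$, where $\Psi$ is a univariate product of cyclotomic polynomials with at
 most $T$ terms.
 A translate of the segment $\sN(g)$ lies in an edge of $\sN(f)$, so $u$ is parallel to a
 difference of exponents of $f$ and $s\leq2^{\sigma+1}$.
 If a prime $p>T$ divided $s$, then $\Psi(x^{su/p})$ would be a proper divisor of $g$ by
 Lemma~\ref{L:cyclo}(2), and $g$ would not be reduced.
 So $\varphi(m)\in\sD$, and again $a$ solves a system~\eqref{Eq:system}.

 Finally, we show that Step (3) finds $G$.
 Every irreducible factor of $G$ lies in $\sP$, for it either divides the lifts, or is
 cyclotomic and has a translate of its Newton polytope in an edge of $\sN(G)$.
 Its multiplicity is less than $T$.
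 By~\eqref{Eq:Ostrowski}, the only multiples of $G$ supported in $A$ are its scalar multiples.
 So in the $(r{+}1)$-dimensional space of polynomials supported in $A$, the line spanned by
 $G$ is the intersection of the subspaces of multiples of the prime powers dividing $G$.
 At most $r$ of these subspaces already have this intersection.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:monomials}$]
 Let $g=\varphi_a(G_0)$ be such a factor.
 Combining terms of $G_0$, we may assume that $\varphi_a$ is injective on $\sA(G_0)$.
 Let $G$ be the image of $G_0$ in the model of $a$.
 Each factor of $G$ has support of diameter at most $\delta$, so $\varphi$ preserves its number
 of terms.
 Hence $G$ is irreducible and not cyclotomic, and by Theorem~\ref{T:lift} it divides every
 lift.
 If $a$ were known, we could list $\varphi(P)$ for all common irreducible factors $P$ of the
 lifts.
 These all divide $f$, and $g$ is among them.

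 Fix a lift $F_\gamma$, and let $U\subset\bR^r$ be the preimage of the linear span of
 $\sA(F_\gamma)$.
 It contains all differences of exponents of $G_0$.
 It has a basis of short vectors $k_i$, each lying in $\Lambda$ or representing some $m_b$, so
 that each $d_i:=\varphi_a(k_i)$ is a difference of exponents of $f$.
 Let $a'$ be any integer solution of the equations $\varphi_{a'}(k_i)=d_i$.
 Then $\varphi_{a'}$ agrees with $\varphi_a$ on $U\cap\bZ^r$, so $g=\varphi_{a'}(G_0)$ up to a
 unit, and the first paragraph applies to $a'$ in place of $a$.

 We therefore run through all $(er\sigma)^{O(r^2)}$ systems of at most $r$ such equations.
 For each solvable system we compute one integer solution $a'$, in polynomial time by the
 Hermite normal form, and list the images of the common irreducible factors of its lifts.
\end{proof}

\begin{remark}
 The list of terms of $f$ need not be available at the outset.
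 If $f$ is given by a straight-line program and a bound on $\sigma$ is known, then sparse
 interpolation recovers its terms in polynomial time~\cite{GS}.

 Theorem~\ref{T:monomials} also applies to components of $\Var(f)$ over $\bC$.
 The number of absolutely irreducible factors of $f$ with at least three terms is bounded by a
 polynomial in $\sigma$~\cite[Proposition 1.4]{AKS}.
 If one of them has at most $T$ terms, then the product of its distinct conjugates is
 irreducible over $\bQ$, is not cyclotomic, and has degree $\sigma^{O(1)}$ in $T-1$ monomials.
 So this product appears in a list computed in time $(T\sigma)^{O(T^2)}$.
 \hfill\qed
\end{remark}

%
\section{Trinomial factors}\label{S:tri}

For trinomials, the case singled out in~\cite{AKS}, we can say more.
With $T=3$, the algorithm of Remark~\ref{R:algorithm} lists every trinomial divisor $g$ of $f$
that is not a product of cyclotomic polynomials, whether or not it is reduced.
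Indeed, $G_*$ is not a unit for such a $g$.
If $M$ has rank two, then $G$ is a polynomial of degree one with three terms, so $G=G_*$ and
$\sN(G_*)$ is a triangle.
If $M$ has rank one, then $\sN(G_*)$ is a segment.
In both cases $\sN(G_*)$ has full dimension, and when $G_*$ is not a unit this is the only
consequence of being reduced that the proof of Theorem~\ref{T:main} used.

The remaining trinomials cannot be listed in polynomial time.
For every divisor $s$ of $N$, the trinomial $1+x^s+x^{2s}$ divides $x^{3N}-1$, and the number
of divisors of $N$ is not bounded by any polynomial in $\log N$.

\begin{example}
 Let $a_1$ and $a_2$ be large integers with no short relation, and consider
 \[
    f\ =\ 1\ +\ x^{3a_1}\ +\ 8x^{3a_2}\ -\ 6x^{a_1+a_2}\,.
 \]
 Neither $a_1$ nor $a_2$ is a difference of exponents of $f$.
 Step (1) finds them from the system with $k_1=(3,0)$ and $k_2=(0,3)$.
 The model is $\bZ^2$, there is one class, and the lift is
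 \[
    1+y_1^3+8y_2^3-6y_1y_2\ =\ (1+y_1+2y_2)\,(1-y_1-2y_2+y_1^2-2y_1y_2+4y_2^2)\,.
 \]
 The first factor gives the trinomial divisor $1+x^{a_1}+2x^{a_2}$.
 A witness set for $\Var(f)$ has exponentially many points, but this decomposition is pulled
 back from that of a plane cubic into a line and a conic.
 \hfill\qed
\end{example}

%
\section{Conclusion}
Apart from cyclotomic factors, a divisor with few terms of a lacunary polynomial comes from a
factorization of small degree in few variables, and the monomial substitution relating the two
can be recovered from the exponents of the polynomial.
This finds the factors with a fixed number of terms in deterministic polynomial time.
Two questions remain.
The exponent in our running time grows with $T$, so Roche's problem is still open when $T$ is
part of the input.
Also, while every member of our list is a divisor and every irreducible factor with at most $T$
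terms appears, we do not decide which members are irreducible.

\end{document}
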